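\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Analytic rising plane bubbles]{Analytic bubbles and the selection of the rise speed\\ for the Birkhoff--Carter problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The equations for a long plane bubble rising steadily through an ideal liquid in a vertical channel do not determine its Froude number $F$. We study whether regularity at the apex does. We prove that there is a bubble with real-analytic boundary whose Froude number satisfies $0.21<F_*<0.238$, that no faster bubble is analytic, and that $F_*$ is isolated among the speeds of analytic bubbles. We also prove that there is a second, slower analytic bubble, and that all bubbles with $F\le F_*$ are $C^\infty$. Thus regularity alone does not determine the speed, but there is a unique fastest analytic bubble. The main ingredients are a class of Stieltjes transforms preserved by the Bernoulli condition and a comparison principle for the Schwarz function of the free surface along the wall.
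\end{abstract}

\maketitle

\section{Introduction}

We consider the free boundary problem
\begin{equation}\label{eq:BC}\tag{BC}
\left\{
\begin{aligned}
&\Delta\psi=0 &&\text{in the part of }\{|x|<\ell\}\text{ above }\Gamma,\\
&\psi=\pm U\ell &&\text{on }x=\pm\ell,\\
&\psi=0,\quad |\nabla\psi|^2+2gy=0 &&\text{on }\Gamma .
\end{aligned}
\right.
\end{equation}
It describes an infinitely long bubble, bounded by the curve $\Gamma$, that rises with speed $U$ in a vertical channel. In the frame of the bubble, the liquid has a bounded stream function $\psi$, arrives from $y=+\infty$, and falls along the walls in two thin jets. The same problem models the late stage of the single-mode Rayleigh--Taylor instability. Its only dimensionless parameter is the Froude number
\[
F:=U/\sqrt{2g\ell}.
\]
By a \emph{bubble} we mean a solution that is symmetric about the axis $x=0$ and in which the liquid moves downwards and away from the axis; see Definition~\ref{def:bubble}.

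After the work of Dumitrescu~\cite{Du} and Davies and Taylor~\cite{DT} on round tubes, Birkhoff and Carter~\cite{BC} reduced \eqref{eq:BC} to an integral equation and computed $F\approx0.23$. Garabedian~\cite{Ga} argued that there is a continuum of solutions and proposed to select the fastest one. However, the computations of Vanden-Broeck~\cite{VB1} give rounded bubbles for all $F$ up to about $0.36$, and cusped ones beyond. He recovered the value $0.23$ numerically as a limit of small surface tension~\cite{VB2}.

This leaves the question of whether a speed is distinguished within \eqref{eq:BC} itself. The free surface is analytic except possibly at the apex, where the Bernoulli condition degenerates, so the natural criterion is regularity at that point. The choice among the steady states was studied formally and numerically by Inogamov and Chekhlov~\cite{IC}. Cherniavski and Shtemler~\cite{CS} reported from their computations that the derivative of the curvature jumps at the apex for every $F$ except $F\approx0.23$. To our knowledge, it has not been proved that a bubble with analytic boundary exists, nor decided whether it would be unique.

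Our main result answers both questions. We call a bubble \emph{analytic} if $\Gamma$ is a regular real-analytic curve, the apex included.

\begin{theorem}\label{thm:intro}
For every $F>0$ there is, up to scaling, exactly one bubble with Froude number $F$. There exist numbers $0<F_{**}<F_*$ such that:
\begin{itemize}
\item[(i)] $0.21<F_*<0.238$.
\item[(ii)] A bubble with $F\ge F_{**}$ is analytic if and only if $F=F_*$ or $F=F_{**}$.
\item[(iii)] For every $F\le F_*$, the curve $\Gamma$ is $C^\infty$, of Gevrey class $2$, and has nonzero curvature at the apex.
\end{itemize}
\end{theorem}

\begin{remark}
By (iii), no finite order of smoothness selects a speed, and the jump reported in \cite{CS} does not occur for $F\le F_*$. By (ii), analyticity does not give uniqueness either. On the other hand, Garabedian's rule does select a unique speed once it is restricted to analytic bubbles, and (i) is consistent with the classical value $0.23$.
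\end{remark}

A more precise version is Theorem~\ref{thm:main}. We do not classify the analytic bubbles with $F<F_{**}$, and we do not prove that $F_*$ is the limit selected by surface tension.

\subsection{Sketch of the proof}
We map the liquid conformally onto the half-plane $\Re p>0$ slit along $[1,\infty)$, with the apex at $p=0$. In suitable units, the Bernoulli condition for the complex velocity $q$ becomes
\[
\frac{\mathrm d}{\mathrm d r}\,|q(i\sqrt r)|^2=\frac1{1+r}\,\Re\frac1{q(i\sqrt r)} .
\]
The first step is to look for solutions of the form
\begin{equation}\label{eq:mixture}
q(p)=c\int_{[0,1]}\frac{p}{1+\tau p}\dd\nu(\tau),
\end{equation}
with $\nu$ a probability measure. If such a function is inserted on the right-hand side, the left-hand side determines a new function of the same form. A fixed point is holomorphic at $p=0$, and it is the bubble with speed $F_*$.

To study the other bubbles, let $z=y+ix$ and let $S$ be the Schwarz function of $\Gamma$, so that $S(z)=\bar z$ on $\Gamma$. The function $E=z+S(z)$ satisfies
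\[
E\,\frac{\mathrm dE}{\mathrm dz}=E-q^2 .
\]
It can be continued into the liquid until it vanishes, and it can always be continued along the wall, where $\Im E$ tends to a limit $\beta$ far upstream. If the bubble is analytic and no zero of $E$ intervenes, then $\beta=\ell$. Along the wall the equation turns into a cooperative system, from which we deduce that $\beta$ is a nonincreasing function of $\ell$ at fixed flux. For $F>F_*$ this gives $\beta>\ell$. A sweeping argument then excludes zeros, so these bubbles are not analytic.

For slow bubbles, in contrast, $E$ cannot be continued to the whole liquid. As $F$ decreases from $F_*$, the first zero of $E$ must appear on the axis. It can do so only if $E$ is real on the axis near the apex, and this forces the bubble to be analytic. This defines $F_{**}$.

\subsection{Related results and further questions}
The existence and uniqueness statement in Theorem~\ref{thm:intro} is auxiliary. It uses Schauder's theorem and the comparison method of Lavrentiev and Serrin; see \cite{Se}. Variational methods give related gravity jets~\cite{ACF} and, in the axisymmetric case, the possible leading-order shapes at a stagnation point~\cite{VW}. These results do not address analyticity at such a point.

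Continuing a free surface flow by a complex differential equation is an idea of Lewy~\cite{Le}, and reflection also underlies the difference-differential equation of \cite{Ga}. Plotnikov and Toland~\cite{PT} combined such a continuation with sign information to construct convex extreme Stokes waves. The technique of iterating a nonlocal nonlinear equation within Stieltjes transforms of probability measures is used by Castro, Enciso and Fern\'andez~\cite{CEF} for a transport equation. The stability of this class under Wiener--Hopf factorization is known from the theory of L\'evy processes~\cite{Ro,Kw}.

We expect, but do not prove, that there are infinitely many analytic bubbles, with speeds tending to zero. It would be interesting to relate them to the branches of capillary bubbles computed in \cite{VB2,DV}. The axisymmetric problem and the time-dependent problem are not treated here.

\subsection{Organization of the paper}
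Section~\ref{sec:family} constructs the family of bubbles, and Section~\ref{sec:stieltjes} the first analytic one. Section~\ref{sec:reflection} studies the equation for $E$. Section~\ref{sec:apex} describes the apex when $F\le F_*$. The main theorem is proved in Section~\ref{sec:main}.

\subsection{Declaration on the use of AI tools}
This paper was written by an AI system. No proof relies on numerical simulation.

\subsection{Notation}
We choose units in which $g=1$ and $U\ell=\pi/2$. Then
\[
\pi F^2=U^3,\qquad \ell=\pi/(2U),
\]
so $F$ decreases as $\ell$ increases. The physical variable is $z=y+ix$. We write $\HH:=\{\Re p>0\}$, we let $\cQ$ be the open first quadrant, and we set $\cQ':=\overline{\cQ}\setminus\{0,1\}$. Closures are taken in $\C$.

\section{The conformal formulation and the family of bubbles}\label{sec:family}

The complex potential $w$, with $\Im w=\psi$ and $w=0$ at the apex, takes the half $x>0$ of the liquid onto the strip $0<\Im w<\pi/2$. We parametrize this strip by $p\in\cQ$ through
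\[
w(p)=-\tfrac12\log(1-p^2).
\]
The imaginary axis corresponds to $\Gamma$, the interval $(0,1)$ to the axis of the channel, and $(1,\infty)$ to the wall. The unknown is $q=\mathrm dw/\mathrm dz$, and the velocity of the liquid is $-\bar q$.

\begin{definition}\label{def:bubble}
A \emph{bubble} is a continuous function $q$ on $\overline\HH$, holomorphic in $\HH$, positive on $(0,\infty)$ and nonzero for $p\ne0$, such that $\theta:=\arg q$ satisfies $0\le\theta\le\pi/2$ in $\cQ$, and $v(\xi):=|q(i\xi)|$ satisfies
\begin{equation}\label{eq:bernoulli}
v(\xi)^2v'(\xi)=\frac{\xi\cos\theta(i\xi)}{1+\xi^2},\qquad \xi>0 .
\end{equation}
We set $U:=q(1)$, $\ell:=\pi/(2U)$ and
\[
z(p):=-\frac{q(0)^2}2+\int_0^p\frac{s\dd s}{(1-s^2)\,q(s)},\qquad \Gamma:=z(i\R).
\]
\end{definition}

Equation \eqref{eq:bernoulli} says that $|q|^2+2\Re z=0$ on the imaginary axis. The condition on $\theta$ says that $\psi_x,\psi_y\ge0$ for $x>0$. It holds whenever each half of $\Gamma$ is a monotone arc, as one sees by comparing $\psi$ with its translates. Part (c) below shows that every bubble yields a solution of \eqref{eq:BC}.

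\begin{lemma}\label{lem:basic}
Let $q$ be a bubble.
\begin{itemize}
\item[(a)] $q\in C^1(\overline\HH\setminus\{0\})$. In $\overline\cQ\setminus[0,\infty)$ we have $0<\theta\le\arg p$ and $\theta<\pi/2$. On $(0,\infty)$ we have $0<pq'/q\le1$.
\item[(b)] $v(r)\to\infty$ as $r\to\infty$ and, with an absolute constant $C$,
\begin{equation}\label{eq:slow}
v(2r)\le Cv(r),\qquad \Big|\log\frac{q(p)}{v(|p|)}\Big|\le C\min\{1,v(|p|)^{-3}\}.
\end{equation}
\item[(c)] $z$ maps $\cQ$ conformally onto $\Omega=\{\ell-h(y)<x<\ell\}$. The function $h$ is continuous, equals $\ell$ for $y\ge-q(0)^2/2$, and is strictly increasing for smaller $y$. Moreover, $h(y)\sqrt{2|y|}\to\pi/2$ as $y\to-\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\log q$ has bounded imaginary part. After a M\"obius change of variable it therefore lies in the Hardy space $H^2$ of the disc. It is the Poisson integral of its boundary values, and Parseval's identity gives
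\begin{equation}\label{eq:parseval}
\int_0^\infty\Big|\log\frac{v(rs)}{q(r)}\Big|^2\frac{\mathrm ds}{1+s^2}=\int_0^\infty\theta(irs)^2\frac{\mathrm ds}{1+s^2}\le C,\qquad r>0.
\end{equation}
Since $v$ is nondecreasing, $v(r)$ and $v(2r)$ are both comparable to $q(r)$. Hence $\rho(t):=\log v(e^t)$ satisfies
\begin{equation}\label{eq:rho}
0\le\rho'(t)=\frac{\xi^2\cos\theta(i\xi)}{(1+\xi^2)v(\xi)^3}\le v(\xi)^{-3}\quad(\xi=e^t),\qquad \int_t^{t+1}\rho'\le C .
\end{equation}
In the variable $\log p=t+i\alpha$, Poisson's formula and the Cauchy--Riemann equations give
\begin{equation}\label{eq:poisson}
\log|q|=\int_\R\partial_\alpha k_\alpha(s)\rho(t+s)\dd s,\qquad
\theta=\int_\R k_\alpha(s)\rho'(t+s)\dd s,\qquad
k_\alpha(s):=\frac1{2\pi}\log\frac{\cosh s+\sin\alpha}{\cosh s-\sin\alpha}.
\end{equation}
For $0<\alpha<\pi/2$, the kernels $k_\alpha$ and $\partial_\alpha k_\alpha$ are even and positive, have masses $\alpha$ and $1$, and are at most $Ce^{-|s|}$ for $|s|\ge1$. The formula for $\theta$ also holds at $\alpha=\pi/2$.

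(a) As $\rho\in C^1$, the boundary values of $\theta$ are locally H\"older continuous. By \eqref{eq:rho} so is $\rho'$, and hence $q$ is $C^1$ up to the boundary. If $\rho'\equiv0$, then $\theta\equiv0$, which contradicts \eqref{eq:rho}. So \eqref{eq:poisson} gives $\theta>0$, and $q'>0$ on $(0,\infty)$. The maximum principle for bounded harmonic functions gives $\theta\le\alpha$, whence $pq'/q\le1$. If $\theta(i\xi)=\pi/2$, then $\rho'=\partial_\alpha\theta\ge1$ there, again contradicting \eqref{eq:rho}.

(b) The bound by $C$ in \eqref{eq:slow} follows from \eqref{eq:rho} and \eqref{eq:poisson}. Suppose that $N:=v(e^t)^3\ge6$. Since $v^3$ is $3$-Lipschitz in $t$, we have $\rho'(t+s)\le2/N$ for $|s|\le N/6$, and \eqref{eq:poisson} gives the bound $C/N$. If $v$ were bounded, $\rho'$ would be bounded and integrable on $(0,\infty)$. Then $\theta(i\xi)\to0$, and \eqref{eq:bernoulli} would make $v$ unbounded.

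(c) By (a), $q(r)\ge Ur$ for $r\le1$, so \eqref{eq:slow} shows that $z$ is well defined and continuous at $0$. It is injective in $\cQ$ because $\Re(\mathrm dz/\mathrm dw)>0$ on the convex strip $w(\cQ)$. The function $z-w/U$ is holomorphic at $p=1$. Hence $(0,1)$ is mapped onto the axis above the apex, and $(1,\infty)$ into the line $x=\ell$, with $y$ decreasing from $+\infty$. Along $p=i\xi$,
\[
\frac{\mathrm dz}{\mathrm d\xi}=-\frac{\xi e^{-i\theta}}{(1+\xi^2)v},
\]
so $x$ increases strictly and $y=-v^2/2$ decreases strictly to $-\infty$. Finally, for $r\ge2$ and $v(r)\ge1$, integration along a circular arc and \eqref{eq:slow} give, with absolute constants,
\begin{equation}\label{eq:arc}
z(re^{i\alpha})-z(ir)=\frac{i(\pi/2-\alpha)}{v(r)}\big(1+O(v(r)^{-3}+r^{-2})\big).
\end{equation}
This identifies the image and the asymptotics of $h$.
\end{proof}

Let $P(y)$ be the value of $q^2$ at the point of the wall of height $y$. By Lemma~\ref{lem:basic},
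\begin{equation}\label{eq:Pdec}
P>0,\qquad P'<0 .
\end{equation}
To compare two bubbles we align their walls, and regard $\psi=\Im w$ as a function of $y$ and of the distance $d=\ell-x$ to the wall.

\begin{lemma}\label{lem:comparison}
Consider two bubbles, and let $\lambda_0:=\max\{1,\ell_1/\ell_2\}$. Then
\[
h_1(y)\le\lambda_0h_2(y/\lambda_0),\qquad \psi_1(y,d)\le\psi_2(y/\lambda_0,d/\lambda_0)\quad\text{for }0<d<h_1(y).
\]
In particular, a bubble is determined by $\ell$. If $\ell_1<\ell_2$, then $P_1>P_2$ on $\R$.
\end{lemma}

\begin{proof}
The quotient $h_1/h_2$ is bounded and $h_2$ is nondecreasing. So there is a least $\lambda\ge\lambda_0$ with $h_1\le\lambda h_2(\cdot/\lambda)$. By the maximum principle, $\psi_1\le\tilde\psi:=\psi_2(\cdot/\lambda)$ in $\Omega_1$.

Suppose that $\lambda>\lambda_0$. The quotient $\lambda h_2(y/\lambda)/h_1(y)$ is a constant larger than $1$ for $y\ge0$, and it tends to $\lambda^{3/2}>1$ as $y\to-\infty$. By minimality of $\lambda$, it equals $1$ at some $y_0<0$. There $h_2(y_0/\lambda)<\ell_2$, so $h_2$ is strictly increasing near $y_0/\lambda$, and $h_1(y)<h_1(y_0)$ for $y<y_0$. Thus the contact point lies on both free surfaces. The function $q_1$ is continuous and nonzero there, even if the point is the apex, because $y_0<0$. Differentiating $\psi_1\le\tilde\psi$ along the curve $\Re w_1=\text{const}$ that leaves the contact point, we get
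\[
2|y_0|=|\nabla\psi_1|^2\le|\nabla\tilde\psi|^2=2|y_0|\lambda^{-3},
\]
which is false. Hence $\lambda=\lambda_0$.

If $\ell_1=\ell_2$, exchanging the bubbles gives $\psi_1=\psi_2$. If $\ell_1<\ell_2$, then $\psi_2-\psi_1$ is nonnegative, is not identically zero, and vanishes on the wall. Hopf's lemma gives $P_1>P_2$.
\end{proof}

\begin{proposition}\label{prop:family}
For every $\ell>0$ there is exactly one bubble. It depends continuously on $\ell$, locally uniformly on $\overline\HH\setminus\{0\}$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{A regularized problem.} Fix $U=\pi/(2\ell)$ and $0<\varepsilon<1$. For a continuous $\sigma:[\varepsilon,\infty)\to[0,1]$ and $\kappa>0$, put
\[
v(\xi):=\frac{\kappa\xi}\varepsilon\quad(\xi\le\varepsilon),\qquad v(\xi)^3:=\kappa^3+3\int_\varepsilon^\xi\frac{s\,\sigma(s)}{1+s^2}\dd s\quad(\xi\ge\varepsilon),
\]
and define $q$ by \eqref{eq:poisson}. The number $q(1)$ is continuous and strictly increasing in $\kappa$. It tends to $0$ as $\kappa\to0$ and to $\infty$ as $\kappa\to\infty$, uniformly in $\sigma$. Hence $q(1)=U$ for a unique $\kappa(\sigma)$, which stays in a compact subset of $(0,\infty)$. With this choice $\rho'$ is bounded uniformly in $\sigma$. The map
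\[
\sigma\longmapsto\cos\min\{\theta(i\,\cdot),\pi/2\}
\]
is then continuous for locally uniform convergence, and its range is equicontinuous. By the Schauder--Tychonoff theorem it has a fixed point.

At the fixed point, $\rho'\le1$ wherever $\theta(ie^t)>\pi/2$. For $\delta>0$, consider the harmonic function
\[
u:=\theta-\alpha-\delta\cosh(t/2)\sin(\alpha/2),\qquad 0\le\alpha\le\pi/2 .
\]
It vanishes for $\alpha=0$, and it is nonpositive for large $|t|$ because $\theta\le\alpha\sup\rho'$. A positive maximum would be attained at a point $(t_0,\pi/2)$ near which $\rho'\le1$. Since $\partial_\alpha\theta$ is the Poisson integral of $\rho'$, we would have $\partial_\alpha u(t_0,\alpha)<0$ for $\alpha$ close to $\pi/2$, a contradiction. Letting $\delta\to0$ gives $0\le\theta\le\pi/2$. Thus \eqref{eq:bernoulli} holds for $\xi>\varepsilon$.

\textbf{Step 2.} \emph{Compactness.} Let $q_n$ be either such solutions with $\varepsilon_n\to0$, or bubbles with $U_n\to U$. In both cases \eqref{eq:parseval} applies. It bounds $\rho_n(0)$ and $\int_t^{t+1}\rho_n'$, and \eqref{eq:bernoulli} then bounds $\rho_n'$ on compact sets. Along a subsequence, $\rho_n$ converges locally uniformly. By \eqref{eq:poisson}, $q_n\to q$ locally uniformly on $\overline\HH\setminus\{0\}$. The limit satisfies \eqref{eq:bernoulli}, \eqref{eq:slow} and $q(1)=U$.

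It remains to check continuity at $0$. If $v(0+)=0$, it follows from \eqref{eq:slow}. Otherwise $\rho'=O(e^{2t})$, and it follows from \eqref{eq:poisson}. So $q$ is a bubble. Uniqueness was proved in Lemma~\ref{lem:comparison}, and together with compactness it gives continuous dependence.
\end{proof}

\section{Stieltjes representation and construction of an analytic bubble}\label{sec:stieltjes}

Let $\cS$ be the class of functions
\[
f(p)=\int_{[0,1]}\frac{\mathrm d\nu(\tau)}{1+\tau p},\qquad p\in\C\setminus(-\infty,-1],
\]
where $\nu$ is a Borel probability measure. We use the classical exponential representation of Markov and Krein; see \cite[Appendix]{KN} or \cite[Chapters 6 and 7]{SSV}.

\begin{lemma}\label{lem:MK}
A function $f$ belongs to $\cS$ if and only if
\[
f(p)=f_\phi(p):=\exp\Big(-\int_0^1\frac{p\,\phi(\tau)}{1+\tau p}\dd\tau\Big)
\]
for a measurable $\phi:[0,1]\to[0,1]$. The function $\phi$ is unique up to null sets.
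\end{lemma}

Write $m(\phi):=\int_0^1\phi=-f_\phi'(0)$. Direct calculation gives
\begin{equation}\label{eq:modulus}
|f_\phi(i\xi)|^2=\exp\Big(-\int_0^1\frac{2\tau\xi^2\phi(\tau)}{1+\tau^2\xi^2}\dd\tau\Big),\qquad
m(\phi)=-\frac1\pi\int_0^\infty\frac{\log|f_\phi(i\xi)|^2}{\xi^2}\dd\xi .
\end{equation}

\begin{proposition}\label{prop:star}
There is $\phi$ with $m:=m(\phi)\ge1/2$ such that $q_*(p):=m^{1/3}p\,f_\phi(p)$ is a bubble. This bubble is analytic.
\end{proposition}

\begin{proof}
The set $\mathcal K:=\{0\le\phi\le1:\ m(\phi)\ge1/2\}$ is convex and weak-$*$ compact in $L^\infty(0,1)$. For $\phi\in\mathcal K$ and $r>0$, define
\begin{equation}\label{eq:D}
D(r):=\frac1{m(\phi)\,r}\int_0^r\Re\Big[\frac1{i\sqrt s\,f_\phi(i\sqrt s)}\Big]\frac{\mathrm ds}{1+s}.
\end{equation}
We claim that $D\in\cS$. Let $\nu$ be the measure representing $f_{1-\phi}$. Since $1/f_\phi=(1+p)f_{1-\phi}$,
\[
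\frac1{p\,f_\phi(p)}=\frac1p+\int_{[0,1]}\frac{1-\tau}{1+\tau p}\dd\nu(\tau).
\]
Expanding at $p=0$, we see that $\mathrm d\mu:=m(\phi)^{-1}(1-\tau)\dd\nu$ is a probability measure. Therefore
\[
D(r)=\int_{[0,1]}\Big[\frac1r\int_0^r\frac{\mathrm ds}{(1+s)(1+\tau^2s)}\Big]\dd\mu(\tau)
=\int_{[0,1]}\Big[\frac1{1-\tau^2}\int_{\tau^2}^1\frac{\mathrm d\sigma}{1+\sigma r}\Big]\dd\mu(\tau),
\]
where the last bracket means $1/(1+r)$ when $\tau=1$. This proves the claim.

By Lemma~\ref{lem:MK}, $D=f_\chi$ for a unique $\chi$. Set $(T\phi)(\tau):=\chi(\tau^2)$. By \eqref{eq:modulus},
\begin{equation}\label{eq:T}
|f_{T\phi}(i\xi)|^2=D(\xi^2).
\end{equation}
Moreover, $D(r)\le r^{-1}\log(1+r)\le(1+r)^{-1/2}$, so
\[
m(T\phi)\ge\frac1{2\pi}\int_0^\infty\frac{\log(1+\xi^2)}{\xi^2}\dd\xi=\frac12 .
\]
Thus $T$ maps $\mathcal K$ into itself. If $\phi_n\to\phi$ weak-$*$, then $D_n\to D$ on $(0,\infty)$ by dominated convergence in \eqref{eq:D}. Compactness and the uniqueness in Lemma~\ref{lem:MK} give $\chi_n\to\chi$ weak-$*$. So $T$ is continuous, and it has a fixed point $\phi$.

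Let $q=cpf_\phi$ with $c^3=m$. Then $v(\sqrt r)^2=c^2rD(r)$ by \eqref{eq:T}, and \eqref{eq:D} gives
\[
\frac{\mathrm d}{\mathrm dr}\,v(\sqrt r)^2=\frac1{1+r}\Re\frac1{q(i\sqrt r)}.
\]
This is \eqref{eq:bernoulli}. In $\cQ$ we have $0\le\arg p-\arg(1+p)\le\theta\le\arg p$, so $q$ is a bubble. Finally, $z'=1/(c(1-p^2)f_\phi)$ is holomorphic and nonzero near the whole imaginary axis, so the bubble is analytic.
\end{proof}

We fix one such bubble, and denote its parameters by $\ell_*$ and $F_*$. It will turn out to be unique.

\section{The reflection equation and a monotonicity lemma}\label{sec:reflection}

For any bubble, put $E(i\xi):=-v(\xi)^2=2\Re z(i\xi)$ for $\xi>0$. By \eqref{eq:bernoulli}, along the imaginary axis $E$ solves
\begin{equation}\label{eq:E}
\frac{\mathrm dE}{\mathrm dp}=\frac p{1-p^2}\Big(\frac1q-\frac qE\Big),\qquad\text{that is,}\qquad \frac{\mathrm d}{\mathrm dz}\frac{E^2}2=E-q^2 .
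\end{equation}
We shall use three elementary facts about this equation.

First, given a nonzero value at a point of $\cQ'$, Picard iteration yields a unique solution in a relative neighborhood of that point. It is holomorphic in the interior, is $C^1$ up to the boundary, and depends continuously on $q$ and on the given value. Thus $E$ extends to a relative neighborhood of the positive imaginary axis. Below, $E$ always denotes a continuation of this solution.

Second, consider a path that starts on the imaginary axis and stays in a compact set $K\subset\cQ'$. Gronwall's inequality bounds $E$ and the derivative of $E^2$ along the path in terms of its length, $K$ and $\max_K|q|^{\pm1}$. So the continuation can stop only where $E$ tends to zero.

Third, a holomorphic continuation of $E$ has no zeros in $\cQ$, by the second form of \eqref{eq:E}.

We call the bubble \emph{reflectable} if $E$ extends holomorphically to all of $\cQ$. In that case $E^2$, and hence $E$, extends continuously to $\cQ'$.

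\begin{remark}\label{rem:analytic}
If the bubble is analytic, Schwarz reflection extends $z$ holomorphically to $p=0$ with $z'(0)\ne0$. Then $q=w'/z'$ is holomorphic at $0$ and has a simple zero there. Near $0$ we have $E(p)=-q(p)q(-p)$, so $E$ is real and positive on some interval $(0,r)$.
\end{remark}

\begin{lemma}\label{lem:wall}
Let $q$ be a bubble.
\begin{itemize}
\item[(a)] If $R$ and $v(R)$ exceed an absolute constant, then $E$ extends without zeros to $\overline\cQ\cap\{|p|\ge R\}$. There, with absolute constants,
\begin{equation}\label{eq:jet}
E(re^{i\alpha})=2\Re z(re^{i\alpha})+\frac{i(\pi-2\alpha)}{v(r)}\big(1+O(v(r)^{-3}+r^{-2})\big).
\end{equation}
\item[(b)] $E$ continues along the whole wall. Write it there as $a(y)+ib(y)$. Then $b$ is positive and increasing, and $\beta:=\lim_{y\to+\infty}b(y)$ is finite. The function $X:=ab$ satisfies $X'=b$ and maps $\R$ onto $\R$.
\item[(c)] From the wall, $E$ continues to a half-strip $\{y\ge y_1,\ 0\le x\le\ell\}$. As $y\to+\infty$, we have $\Re E\to+\infty$ and $\Im E\to\beta-\ell+x$, uniformly in $x$.
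\end{itemize}
\end{lemma}

\begin{proof}
(a) We continue $E$ along the arcs $|p|=r$. The image of such an arc under $z$ has length $O(1/v)$, and $q^2=v^2(1+O(v^{-3}))$ on it. As long as $|E+v^2|\le1$, we have $\mathrm dE/\mathrm dz=1-q^2/E=O(1)$. Hence $E=-v^2+O(1/v)$ on the whole arc, and $\mathrm dE/\mathrm dz=2+O(v^{-3})$. Now \eqref{eq:arc} gives \eqref{eq:jet}.

(b) On the wall, \eqref{eq:E} reads
\begin{equation}\label{eq:ab}
a'=1-\frac{Pa}{a^2+b^2},\qquad b'=\frac{Pb}{a^2+b^2},
\end{equation}
and \eqref{eq:jet} gives
\begin{equation}\label{eq:down}
a+ib=2y+\frac{i\pi+o(1)}{\sqrt{2|y|}}\qquad\text{as }y\to-\infty .
\end{equation}
So $b$ is positive and increasing, and $E$ never approaches zero. By \eqref{eq:ab}, $X'=b$. Thus $X$ is convex and increasing, and $X\to\pm\infty$ as $y\to\pm\infty$. As $y\to+\infty$, we have $|E|^2\ge2X\to\infty$ while $P$ stays bounded. Hence $E'\to1$, $E\sim y$ and $(\log b)'=O(y^{-2})$. Therefore $\beta<\infty$.

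(c) On the cross-sections of the channel we have $\mathrm dE/\mathrm dz=1+O(1/y)$ for large $y$.
\end{proof}

The next lemma is the key comparison between different bubbles.

\begin{lemma}\label{lem:beta}
If $\ell_1<\ell_2$, then $\beta_1\ge\beta_2$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \emph{Ordering far down the jets.} On the wall, set $\Delta:=(E_1^2-E_2^2)/2$ and $M:=(E_1+E_2)/2$, as functions of $y$. Then
\[
\Delta'=\Delta/M-(P_1-P_2),\qquad \Im\Delta=X_1-X_2,\qquad \Im(1/M)<0 .
\]
By \eqref{eq:down}, $\Delta=o(|y|^{1/2})$ and $1/M=1/(2y)+O(|y|^{-5/2})$ as $y\to-\infty$. For $s<y$ with $y$ very negative, the factor $\exp\int_s^yM^{-1}$ thus has modulus comparable to $|y/s|^{1/2}$ and argument in $(-C|y|^{-3/2},0)$. The boundary term at $-\infty$ in Duhamel's formula vanishes, and
\[
\Delta(y)=-\int_{-\infty}^y(P_1-P_2)(s)\exp\Big(\int_s^yM^{-1}\Big)\dd s .
\]
Since $P_1>P_2$ by Lemma~\ref{lem:comparison}, we obtain, for very negative $y$,
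\begin{equation}\label{eq:start}
0<X_1(y)-X_2(y)\le C|y|^{-3/2}|\Delta(y)|=o(|y|^{-1}).
\end{equation}

\textbf{Step 2.} \emph{A cooperative system.} We take $X$ as the independent variable. Let $y_j(X)$ be the inverse of $X_j$, and put $B_j(X):=b_j(y_j(X))$. By \eqref{eq:ab},
\begin{equation}\label{eq:coop}
y_j'=\frac1{B_j},\qquad B_j'=P_j(y_j)\,\frac{B_j^2}{X^2+B_j^4}.
\end{equation}
Let $\eta:=y_2-y_1$. By \eqref{eq:start} and the convexity of $X_2$, for very negative $X$,
\[
0<\eta\le\frac{X_1(y_1)-X_2(y_1)}{b_2(y_1)}=o(|y_1|^{-1/2}).
\]
So $\eta$ is positive near $-\infty$ and tends to zero there. Hence there is $X_0$ with $\eta(X_0)>0$ and $\eta'(X_0)>0$. The latter means that $B_1(X_0)>B_2(X_0)$.

Suppose that $B_1=B_2$ at a first point beyond $X_0$. Up to that point $\eta$ increases, so $y_1<y_2$ there. Lemma~\ref{lem:comparison} and \eqref{eq:Pdec} give $P_1(y_1)>P_2(y_1)>P_2(y_2)$. By \eqref{eq:coop}, $B_1'>B_2'$ at that point, which is impossible. Thus $B_1>B_2$ on $[X_0,\infty)$, and we let $X\to\infty$.
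\end{proof}

\begin{lemma}\label{lem:sweep}
If $\beta>\ell$, then the bubble is reflectable, $\Im E>0$ in $\Omega$, and the bubble is not analytic.
\end{lemma}

\begin{proof}
Put $\Omega_s:=\Omega\cap\{x>s\}$. Let $s_0\ge0$ be the infimum of those $s\in[0,\ell)$ for which $E$ extends holomorphically to $\Omega_s$ with $\Im E>0$. By Lemma~\ref{lem:wall} and compactness, $s_0<\ell$. The property also holds for $s=s_0$.

Suppose that $s_0>0$, and let $L$ be the half-line $\Omega\cap\{x=s_0\}$. The function $E$ extends continuously to $L$. On $L$ we have $0<\arg q^2<\pi$.

If $E(z_0)=0$ for some $z_0\in L$, then \eqref{eq:E} gives
\[
E(z)^2=-2q(z_0)^2(z-z_0)(1+o(1))\qquad\text{as }z\to z_0\text{ in }\Omega_{s_0}.
\]
As $\arg(z-z_0)$ runs over $(0,\pi)$, the argument of the leading term runs over $(2\theta(z_0)-\pi,2\theta(z_0))$, which contains $0$. So $E^2$ takes a positive value in $\Omega_{s_0}$, contrary to $\Im E>0$. Hence $E\ne0$ on $L$, and $E$ continues across $L$.

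If $E$ were real at a point of $L$, then $\partial_y\Im E=-\Im(q^2)/E\ne0$ there, contrary to $\Im E\ge0$ on $L$. Hence $\Im E>0$ on $L$.

It remains to look at the two ends of $L$. On $\Gamma$ we have $\Im E=0$ and $\partial_y\Im E=\sin2\theta>0$, so $\Im E>0$ in $\Omega$ near the endpoint of $L$. For large $y$, Lemma~\ref{lem:wall}(c) gives $\Im E>(\beta-\ell)/2$ on the whole cross-section. By compactness, the property holds for some $s<s_0$. This contradiction shows that $s_0=0$.

Now suppose that the bubble is analytic. By Remark~\ref{rem:analytic}, $E$ is real and positive on the axis just above the apex. Since $q$ is real on the axis, $E$ stays real until it vanishes. On such an interval $\partial_yE=\partial_x\Im E\ge0$, so $E$ never vanishes. Thus $E$ is real on the whole axis, and Lemma~\ref{lem:wall}(c) gives $\beta=\ell$, a contradiction.
\end{proof}

\section{The apex of the slow bubbles}\label{sec:apex}

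In this section $\ell$ ranges over a compact subset of $[\ell_*,\infty)$, and all constants are uniform on that set.

\begin{lemma}\label{lem:linear}
There is $c=c(\ell)\in[U,C]$ such that $q(p)=cp\,(1+O(|p|^{1/3}))$ as $p\to0$ in $\overline\HH$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{lem:comparison} to $q$ and $q_*$, with $\lambda_0=\ell/\ell_*$. It gives $h(y)<\ell$ for $y<0$, so $q(0)=0$. The two stream functions being compared both vanish on the axis $\{d=\ell,\ y>0\}$. Comparing their normal derivatives gives $q\le Cy$ there. Since $q(p)\ge Up$ on $(0,1)$, we have $y=z(p)\le Cp$ for $p\le1/2$. So the nonincreasing function $q(p)/p$ has a limit $c\in[U,C]$ at $0$. By \eqref{eq:slow}, $v(\xi)\le C\xi$.

Let $\vartheta:=\arg p-\theta\in[0,\arg p]$. By \eqref{eq:rho}, there is $K\ge2$ such that
\[
\partial_\alpha\vartheta=1-\frac{\xi^2\sin\vartheta}{(1+\xi^2)v^3}\le1-\frac{\vartheta}{K\xi}\qquad\text{at }p=i\xi,\quad0<\xi\le1 .
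\]
For $\delta>0$, consider the harmonic function $\vartheta-K\Im p+\delta\log|p|$ in $\cQ\cap\{|p|<1\}$. It is nonpositive on the real axis, on the unit circle and near $0$. At a positive maximum on the imaginary axis its outward derivative would be negative, which is impossible. Letting $\delta\to0$, we get
\[
0\le\vartheta\le K\Im p\qquad\text{for }|p|\le1 .
\]

By the Cauchy--Riemann equations, $\log(q(r)/(cr))=O(r)$ on $(0,1)$. Next, Parseval's identity for $\log(q(p)/p)$ gives
\[
\int_0^\infty\Big|\log\frac{v(rs)}{s\,q(r)}\Big|^2\frac{\mathrm ds}{1+s^2}=\int_0^\infty\frac{\vartheta(irs)^2}{1+s^2}\dd s\le\int_0^\infty\frac{\min\{Krs,2\}^2}{1+s^2}\dd s\le Cr .
\]
Put $\epsilon:=|\log(v(r)/q(r))|\le C$. Since $v$ is monotone, the logarithm on the left has modulus at least $\epsilon/2$ on one of the intervals $[1,e^{\epsilon/2}]$ and $[e^{-\epsilon/2},1]$. Hence $\epsilon^3\le Cr$. Together with \eqref{eq:rho}, this gives $\rho(t)-t-\log c=O(e^{t/3})$ on $\R$. By \eqref{eq:poisson}, $\log|q(p)/(cp)|=O(|p|^{1/3})$. The bound for $\vartheta$ completes the proof.
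\end{proof}

\begin{lemma}\label{lem:apex}
There is $r_0>0$ such that $E$ extends to $\overline\cQ\cap\{0<|p|\le r_0\}$, with $|E/(c^2p^2)-1|\le1/4$. Either the bubble is analytic, or $\Im E$ has no zero on $(0,r_0]$. In both cases $\Gamma$ is a regular curve of Gevrey class $2$, with curvature $c^4$ at the apex.
\end{lemma}

\begin{proof}
Write $E=c^2p^2(1+u)$ and $\zeta:=1/(c^3p)$, so that $\zeta$ lies in the fourth quadrant. While $|u|\le1/4$, equation \eqref{eq:E} and Lemma~\ref{lem:linear} give
\[
\frac{\mathrm du}{\mathrm d\zeta}=-\frac u{1+u}+O(|\zeta|^{-1/3}).
\]
We integrate along the segments $\zeta=-is+te^{i\pi/4}$, $0\le t\le\sqrt2\,s$, on which $|\zeta|\ge s/\sqrt2$. At $t=0$ we have $u=O(s^{-1/3})$. If $|u|=1/4$, then $|\arg(1+u)|<\pi/12$, and so
\[
\frac12\frac{\mathrm d}{\mathrm dt}|u|^2=-|u|^2\Re\frac{e^{i\pi/4}}{1+u}+O(s^{-1/3})\le-\frac1{40}+O(s^{-1/3}).
\]
For large $s$ it follows that $|u|<1/4$ on the whole segment. These segments fill a neighborhood of infinity in the closed quadrant, which proves the first assertion.

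On $(0,r_0]$, the function $b:=\Im E$ satisfies
\begin{equation}\label{eq:axis}
\frac{\mathrm db}{\mathrm dp}=\frac{p\,q}{(1-p^2)|E|^2}\,b ,
\end{equation}
and the coefficient is comparable to $p^{-2}$. So $b$ vanishes either identically or nowhere, and $|b(p)|\le Ce^{-2\gamma/p}$ for some $\gamma>0$.

The formula $q(-p):=-E(p)/q(p)$ agrees with $q$ on the imaginary axis, so it continues $q$ across that axis. This shows that $\Gamma$ is analytic away from the apex. Together with conjugation, it also extends $q(p)/p$ to a bounded holomorphic function in the disc $|p|<r_0$ slit along $(-r_0,0]$. The jump at $-s$ has modulus $2|b(s)|/(sq(s))$. By Cauchy's formula,
\[
\frac{q(p)}p=H(p)+\int_0^{r_0}\frac{j(s)}{s+p}\dd s,\qquad |j(s)|=\frac{|b(s)|}{\pi s\,q(s)}\le Ce^{-\gamma/s},
\]
with $H$ holomorphic in the full disc.

Recall that $z'=p/((1-p^2)q)$, so $z'(0)=1/c$. If $b\equiv0$, then $j\equiv0$ and the bubble is analytic. In general, $|s+p|\ge s$ for $p\in\overline\HH$. Hence the $n$-th derivative of $q/p$ is bounded by $C^{n+1}(n!)^2$ near $0$ in $\overline\HH$, and the same type of bound holds for $z$. Finally, $x\sim\xi/c$ and $y\sim-c^2\xi^2/2$ on $\Gamma$, which gives the curvature.
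\end{proof}

\section{Proof of the main theorem: quantitative statement and estimates}\label{sec:main}

Theorem~\ref{thm:intro} follows from Proposition~\ref{prop:family}, Lemma~\ref{lem:apex} and the next result, with $F_{**}$ the Froude number corresponding to $\ell_{**}$.

\begin{theorem}\label{thm:main}
Let $q_*=m^{1/3}pf_\phi$ be the analytic bubble of Proposition~\ref{prop:star}.
\begin{enumerate}
\item It is the only bubble for which $q$ extends holomorphically to $\C\setminus(-\infty,-1]$. In particular, it is the only bubble of the form \eqref{eq:mixture}.
\item No bubble with $\ell<\ell_*$ is analytic.
\item There is $\ell_{**}\in(\ell_*,\infty)$ such that the bubble with $\ell=\ell_{**}$ is analytic and those with $\ell_*<\ell<\ell_{**}$ are not.
\item The function $\phi$ is decreasing, and
\[
\frac12\le m\le\sqrt{\frac35},\qquad \frac m{(1+m)^3}\le\pi F_*^2\le\frac m{8^m}.
\]
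Consequently, $0.21<F_*<0.238$.
\end{enumerate}
\end{theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main} -- (1) and (2)}]
Suppose that $q$ is holomorphic in $\C\setminus(-\infty,-1]$. Then $E(p)=-q(p)q(-p)$ is holomorphic near $\cQ\cup(0,1)$ and real on $(0,1)$. By Lemma~\ref{lem:wall}(c), $\beta=\ell$. This applies to $q_*$, so Lemma~\ref{lem:beta} gives
\begin{equation}\label{eq:betaell}
\beta\ge\ell_*>\ell\quad\text{if }\ell<\ell_*,\qquad\qquad \beta\le\ell_*<\ell\quad\text{if }\ell>\ell_* .
\end{equation}
Thus $\beta=\ell$ only for $\ell=\ell_*$, which proves (1). Part (2) follows from \eqref{eq:betaell} and Lemma~\ref{lem:sweep}.
\end{proof}

Let $\cG$ be the set of $\ell\ge\ell_*$ for which $E$ extends to a solution of \eqref{eq:E} without zeros on all of $\cQ'$. It contains $\ell_*$, because $-q_*(p)q_*(-p)$ is positive on $(0,1)$ and $E$ never vanishes on the wall.

\begin{lemma}\label{lem:open}
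The set $\cG$ is relatively open in $[\ell_*,\infty)$. If $\ell\in\overline\cG\setminus\cG$, then the corresponding bubble is analytic.
\end{lemma}

\begin{proof}
Let $\ell_0\in\cG$. By Lemmas~\ref{lem:apex} and~\ref{lem:wall}(a) and Proposition~\ref{prop:family}, there are $r_0$ and $R$ such that, for all $\ell\ge\ell_*$ near $\ell_0$, the function $E$ extends without zeros to the parts $|p|\le r_0$ and $|p|\ge R$ of $\cQ'$.

Near $p=1$ we use the variable $w$, in which $\mathrm dE/\mathrm dw=1/q-q/E$. There are $\gamma>0$ and $w_1$ such that $\Re(1/q)\ge\gamma$, and hence $|q|\le1/\gamma$, for $\Re w\ge w_1$ and $\ell$ near $\ell_0$. Suppose that
\begin{equation}\label{eq:section}
\Re E>\gamma^{-2}\qquad\text{on the segment }\Re w=w_1 .
\end{equation}
Then $\Re E$ increases along each line $\Im w=\text{const}$, so $E$ extends without zeros to $\Re w\ge w_1$. By Lemma~\ref{lem:wall}(c), we may choose $w_1$ so large that \eqref{eq:section} holds for $\ell=\ell_0$.

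The remaining set $\overline\cQ\cap\{r_0\le|p|\le R,\ \Re w\le w_1\}$ is a compact, simply connected subset of $\cQ'$. By continuous dependence, for $\ell$ near $\ell_0$ the solution exists there, has no zeros, and satisfies \eqref{eq:section}. The pieces agree on their common arcs by uniqueness for \eqref{eq:E}. Hence $\cG$ is open.

Now let $\ell_n\in\cG$ and $\ell_n\to\ell$. The functions $E_n$ are locally bounded in $\cQ$, uniformly in $n$, and they converge to $E$ near the imaginary axis. By Montel's theorem, the limit bubble is reflectable. So $E$ has no zeros in $\cQ$, on the imaginary axis or on the wall. Suppose that this bubble is not analytic. By Lemma~\ref{lem:apex}, $\Im E\ne0$ on $(0,r_0]$. Equation \eqref{eq:axis} holds on $(0,1)$ up to the first zero of $E$, and it shows that $|\Im E|$ increases. So there is no such zero, and $\ell\in\cG$.
\end{proof}

\begin{lemma}\label{lem:bounded}
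The set $\cG$ is bounded.
\end{lemma}

\begin{proof}
Suppose that $\ell\to\infty$ along a sequence in $\cG$, so that $U\to0$. By \eqref{eq:slow}, $|q|$ is comparable to $U$ on each compact subset of $\overline\cQ\setminus\{0\}$, uniformly along the sequence. The function $G:=UE$ satisfies
\[
\frac{\mathrm d}{\mathrm dp}\frac{G^2}2=\frac p{1-p^2}\Big(\frac Uq\,G-U^2q\Big),\qquad G(i\xi)=-Uv(\xi)^2\longrightarrow0 .
\]
By Gronwall's inequality, the functions $G^2$ are uniformly bounded and uniformly Lipschitz on compact subsets of $\cQ'$. Every limit is holomorphic in $\cQ$, is continuous on $\cQ'$ and vanishes on the imaginary axis. It therefore vanishes identically. In particular, $E=o(1/U)$ at the points $p=2$ and $p=3$ of the wall. On the wall $0<b\le\beta\le\ell_*$ by \eqref{eq:betaell}, so
\begin{equation}\label{eq:small}
X|_{p=2}-X|_{p=3}=o(1/U).
\end{equation}

Now fix a large absolute constant $V$, and define $r$ by $v(r)=V$. Then $r\to\infty$ along the sequence, and \eqref{eq:jet} gives $b\ge1/V$ at $p=r$. Since $b$ increases with $y$, we have $b\ge1/V$ for $2\le p\le3$. Using $X'=b$, we find
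\[
X|_{p=2}-X|_{p=3}\ge\frac1V\int_2^3\frac{p\dd p}{(p^2-1)q(p)}\ge\frac1{CU}.
\]
This contradicts \eqref{eq:small}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main} -- (3)}]
Set $\ell_{**}:=\inf\big([\ell_*,\infty)\setminus\cG\big)$. By Lemmas~\ref{lem:open} and~\ref{lem:bounded}, $\ell_*<\ell_{**}<\infty$ and $\ell_{**}\in\overline\cG\setminus\cG$. So the bubble with $\ell=\ell_{**}$ is analytic.

Let $\ell_*<\ell<\ell_{**}$, so that $\ell\in\cG$. If this bubble were analytic, Remark~\ref{rem:analytic} and \eqref{eq:axis} would make $E$ real on all of $(0,1)$. Then $\beta=\ell$ by Lemma~\ref{lem:wall}(c), contrary to \eqref{eq:betaell}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main} -- (4)}]
For $q_*$ we have $E=m^{2/3}p^2f_\phi(p)f_\phi(-p)$. The Stieltjes inversion formula gives
\[
\pi\phi(1/p)=\arg E(p+i0)\qquad\text{for almost every }p>1 .
\]
Since $1/p$ increases with $y$ along the wall, $\phi$ is decreasing provided that $\kappa:=a/b=\cot\arg E$ increases with $y$. By \eqref{eq:ab},
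\[
\kappa'=\frac{1-N}b,\qquad N:=\frac{2P}b\,\frac\kappa{1+\kappa^2}.
\]
Near $y=-\infty$ we have $N<0$. At a first point with $N=1$, we would have $\kappa>0$ and $\kappa'=0$. Since $(P/b)'<0$, this would give $N'<0$, which is impossible. Hence $\kappa'>0$, and $\phi$ is decreasing.

Chebyshev's integral inequality and the constraint $0\le\phi\le1$ now give, respectively,
\[
m\log2\le\int_0^1\frac{\phi(\tau)}{1+\tau}\dd\tau\le\log(1+m).
\]
As $\pi F_*^2=q_*(1)^3=mf_\phi(1)^3$, the two bounds for $\pi F_*^2$ follow.

To bound $m$ from above, we use Chebyshev's inequality again:
\[
\frac\pi2-\theta(i\xi)=\int_0^1\frac{\xi\,\phi(\tau)}{1+\tau^2\xi^2}\dd\tau\ge m\arctan\xi .
\]
By concavity of the sine, $\cos\theta(i\xi)\ge m\xi(1+\xi^2)^{-1/2}$. We integrate \eqref{eq:bernoulli}, use $v^3=m\xi^3|f_\phi(i\xi)|^3$, and apply Jensen's inequality:
\[
|f_\phi(i\xi)|^3\ge\int_0^1\frac{3s^2\dd s}{(1+s^2\xi^2)^{3/2}}\ge\Big(1+\frac35\xi^2\Big)^{-3/2}.
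\]
By \eqref{eq:modulus},
\[
m\le\frac1\pi\int_0^\infty\frac{\log(1+\frac35\xi^2)}{\xi^2}\dd\xi=\sqrt{\frac35}.
\]
Both $m(1+m)^{-3}$ and $m8^{-m}$ decrease for $m\ge1/2$. Hence $0.1386<\pi F_*^2\le2^{-5/2}$, which gives $0.21<F_*<0.238$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACF} H.~W. Alt, L.~A. Caffarelli and A.~Friedman, Jet flows with gravity, \emph{J. Reine Angew. Math.} 331 (1982), 58--103.

\bibitem{BC} G.~Birkhoff and D.~Carter, Rising plane bubbles, \emph{J. Math. Mech.} 6 (1957), 769--779.

\bibitem{CEF} \'A.~Castro, A.~Enciso and A.~J. Fern\'andez, H\"older estimates up to the singular time for the C\'ordoba--C\'ordoba--Fontelos equation, arXiv preprint (2026).

\bibitem{CS} V.~M. Cherniavski and Yu.~M. Shtemler, The nonlinear asymptotic stage of the Rayleigh--Taylor instability with wide bubbles and narrowing spikes, in \emph{Nonlinear Dynamics and Predictability of Geophysical Phenomena}, Geophys. Monogr. 83, AGU, 1994; arXiv:1308.6649.

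\bibitem{DT} R.~M. Davies and G.~I. Taylor, The mechanics of large bubbles rising through extended liquids and through liquids in tubes, \emph{Proc. Roy. Soc. London A} 200 (1950), 375--390.

\bibitem{DV} A.~Doak and J.-M. Vanden-Broeck, Solution selection of axisymmetric Taylor bubbles, \emph{J. Fluid Mech.} 843 (2018), 518--535.

\bibitem{Du} D.~T. Dumitrescu, Str\"omung an einer Luftblase im senkrechten Rohr, \emph{Z. Angew. Math. Mech.} 23 (1943), 139--149.

\bibitem{Ga} P.~R. Garabedian, On steady-state bubbles generated by Taylor instability, \emph{Proc. Roy. Soc. London A} 241 (1957), 423--431.

\bibitem{IC} N.~A. Inogamov and A.~V. Chekhlov, Multiplicity and uniqueness in the theory of Rayleigh--Taylor instability: possible stationary solutions and the choice between them, \emph{Dokl. Akad. Nauk} 328 (1993), 311--314.

\bibitem{KN} M.~G. Krein and A.~A. Nudelman, \emph{The Markov Moment Problem and Extremal Problems}, Amer. Math. Soc., 1977.

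\bibitem{Kw} M.~Kwa\'snicki, Spectral analysis of subordinate Brownian motions on the half-line, \emph{Studia Math.} 206 (2011), 211--271.

\bibitem{Le} H.~Lewy, A note on harmonic functions and a hydrodynamical application, \emph{Proc. Amer. Math. Soc.} 3 (1952), 111--113.

\bibitem{PT} P.~I. Plotnikov and J.~F. Toland, Convexity of Stokes waves of extreme form, \emph{Arch. Ration. Mech. Anal.} 171 (2004), 349--416.

\bibitem{Ro} L.~C.~G. Rogers, Wiener--Hopf factorization of diffusions and L\'evy processes, \emph{Proc. London Math. Soc.} 47 (1983), 177--191.

\bibitem{SSV} R.~L. Schilling, R.~Song and Z.~Vondra\v{c}ek, \emph{Bernstein Functions}, 2nd ed., De Gruyter, 2012.

\bibitem{Se} J.~Serrin, Uniqueness theorems for two free boundary problems, \emph{Amer. J. Math.} 74 (1952), 492--506.

\bibitem{VB1} J.-M. Vanden-Broeck, Bubbles rising in a tube and jets falling from a nozzle, \emph{Phys. Fluids} 27 (1984), 1090--1093.

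\bibitem{VB2} J.-M. Vanden-Broeck, Rising bubbles in a two-dimensional tube with surface tension, \emph{Phys. Fluids} 27 (1984), 2604--2607.

\bibitem{VW} E.~Varvaruca and G.~S. Weiss, Singularities of steady axisymmetric free surface flows with gravity, \emph{Comm. Pure Appl. Math.} 67 (2014), 1263--1306.

\end{thebibliography}

\end{document}
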